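# Braid invariance and rigidity of random branched coverings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the complex structure of a large uniform simple covering of the sphere by itself hardly depends on the position of its critical values. If these follow a path of length $\ell$, a typical pole of a covering of degree $n$ moves by $O(\ell n^{-1/4})$. We identify the common complex structure as that of the Liouville quantum gravity sphere, whose metric is the limit of the oriented distance of Duchi, Poulalhon and Schaeffer. It follows that any product of $o(n^{1/4}/\log n)$ permutation braids, acting by Hurwitz moves, preserves the distances of a random factorization to first order.

## 1 Introduction

Hurwitz showed that $2n-2$ distinct complex numbers are the critical values of exactly $(2n-2)!\,n^{n-3}/n!$ rational functions of degree $n\ge3$, up to a Möbius change of variable. This number does not depend on the critical values. We show that the large scale geometry of a typical such function does not depend on them either.

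A covering has two kinds of geometry. One is its complex structure, recorded for instance by the positions of its poles. The other is combinatorial: a closed curve through the critical values lifts to a planar map called a *galaxy*. Other curves give other galaxies, related by the action of the braid group. Duchi, Poulalhon and Schaeffer [DPS] encoded oriented distances in galaxies by trees and conjectured convergence to the Brownian sphere. They ended by asking how the various discrete metrics of a covering relate to its complex structure. We answer this for oriented distances, with three results.

**a.** *Rigidity.* When the critical values move, the poles almost stay put (Theorem 1). They are distributed according to the Liouville measure, and the oriented distance between two sheets is the Liouville distance between their poles (Theorem 2).

**b.** *Braid invariance.* Galaxies of one covering that differ by a braid of moderate complexity converge to the *same* Brownian sphere, not merely to spheres with the same law (Corollary 1).

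**c.** *Equidistribution.* The Liouville measure is the limit for every deterministic choice of critical values whose mutual distances have ratios at most $\exp(o(n^{1/4}))$ (Corollary 2).

Zvonkine [Z] proposed coverings as a model of two-dimensional gravity. The Brownian sphere of Le Gall and Miermont [LG3, Mi] was identified with Liouville quantum gravity (LQG) by Miller and Sheffield [MS]. Conformal convergence is known for triangulations in the Cardy embedding [HS] and for uniformized tree-weighted maps [HY]. The preprint [O] treats uniformized Fortuin–Kasteleyn maps together with their metric. A map is a covering with three critical values, which cannot move, so **a**, **b** and **c** have no counterpart in these works.

Rigidity comes from a degree count on Hurwitz space. The principle that a small intermediate degree forces equidistribution is due to Dinh and Sibony [DS]. We then need one position of the critical values at which the limit can be identified (Proposition 1). For this we build a map of bounded energy from a strong coupling, a strategy close to those of [GMS, H]. We prove that its limit is conformal by an argument modelled on Sullivan's exclusion of invariant line fields.

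## 2 Statement of the main theorems

### 2.1 Coverings and distances

Let $n\ge4$ and $N=2n-2$. Throughout, $\tau=(\tau_1,\dots,\tau_N)$ is uniform among the $h_n=(2n-2)!\,n^{n-3}$ transitive tuples of transpositions of $\{1,\dots,n\}$ with product the identity.

It determines a rational function $f$ with critical values $u_j=e^{2\pi ij/N}$ and labelled poles $p_1,\dots,p_n$, such that $\tau_j$ is the monodromy along the ray from $\infty$ to $u_j$. We normalize the source by $(p_1,p_2,p_3)=(0,1,\infty)$.

Let $d_\tau(a,b)$ be the least $k$ such that some subword of $(\tau_1\cdots\tau_N)^k$, applied from left to right, takes $a$ to $b$.

The galaxy is the preimage of the oriented unit circle. Each pole lies in one *black* face, and $\tau_j$ exchanges the two black faces at the $j$th critical point. So, up to a bounded error, $d_\tau(a,b)$ is the oriented distance of [DPS] from face $a$ to face $b$, measured in turns of the circle.

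### 2.2 Moving the critical values

A *path* $\mathbf v$ is a piecewise $C^1$ family of $N$ distinct complex numbers $v_j(t)$, starting from $\mathbf u=(u_j)$. Its *length* is
$$|\mathbf v|=\int\max_{j\ne l}\frac{|v_j'-v_l'|}{|v_j-v_l|}\,dt .$$
The function $f$ can be continued along $\mathbf v$, and we write $p_a(\tau,\mathbf v)$ for the final poles. The final function is uniform among those with the final critical values.

**Theorem 1.** There is an absolute constant $C$ such that, for all $n$, $a$ and $\mathbf v$, the spherical length $L_a$ of the trajectory of $p_a$ satisfies
$$\mathbb E L_a^2\le C\,|\mathbf v|^2\,n^{-1/2}.$$

### 2.3 The limit

Let $\mu$ and $D$ be the measure and metric of the unit area $\sqrt{8/3}$-LQG sphere, embedded in $\hat{\mathbb C}$ with three independent samples of $\mu$ at $0,1,\infty$. We normalize $D$ as $3^{-1/2}$ times the usual metric of the Brownian sphere. The measure $\mu$ determines the underlying field [BSS], and hence $D$.

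**Theorem 2.** The factorizations $\tau$ can be coupled with $(\mu,D)$ so that the following holds. For every deterministic sequence of paths with $|\mathbf v|=o(n^{1/4})$ there are random sets $A_n$ of sheets such that, with $p_a=p_a(\tau,\mathbf v)$, in probability,
$$\frac{|A_n|}n\to1,\qquad \frac1n\sum_a\delta_{p_a}\to\mu,\qquad \max_{a,b\in A_n}\left|n^{-1/4}d_\tau(a,b)-D(p_a,p_b)\right|\to0 .$$

Let $\theta_1<\dots<\theta_N$ be the order statistics of uniform angles, independent of $\tau$. Let $\mathbf v^*$ move the angle of $u_j$ linearly to $\theta_j$.

**Proposition 1.** For a suitable coupling, the conclusion of Theorem 2 holds for $\mathbf v^*$, with $A_n=\{1,\dots,n\}$.

Theorem 1 is proved in Section 4 and Proposition 1 in Section 5.

## 3 Geometric consequences

### 3.1 Short paths

A *permutation braid* is a positive braid in which any two strands cross at most once.

**Lemma 1.**

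1. With probability tending to one, $|\mathbf v^*|=O(\log n)$.
2. Any configuration of diameter $1$ and minimal distance $1/M$ is reached, up to order, by a path of length $O(\log nM)$.
3. Any permutation braid is represented by a path of length $O(\log n)$.

*Proof.* Let $\Delta$ be affine and positive on $[0,1]$, with end values in ratio at most $M$. Then $|\Delta'|/\Delta\le\min(M,1/t+1/(1-t))$, whose integral is $O(\log 2M)$. Applied to differences of angles, which exceed $n^{-3}$ with high probability, this gives 1.

Next, $(e^{2\pi itj/N}-1)/(it)$, for $t$ from $1$ to $0$, unrolls the roots of unity onto a line at cost $O(\log n)$.

For 2, rotate so that all differences $x+iy$ satisfy $|y|\le CN^2|x|$. Shrinking imaginary parts to zero costs $\int_0^1\min(CN^2,1/t)\,dt$. Then interpolate linearly on the line.

For 3, rescale the unrolled points to $1,\dots,N$ and let $s$ be the permutation. Move $j$ linearly to $j+is(j)$, then to $is(j)$, and turn back to the real axis by a right angle. The cost is $O(\log n)$. Exactly the inverted pairs cross, once each and with a common sign, which complex conjugation reverses. □

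*Proof of Theorem 2.* By Theorem 1 and Lemma 1, the mean over $a$ of the distance from $p_a(\tau,\mathbf v)$ to $p_a(\tau,\mathbf v^*)$ tends to zero in probability. Discard the $o(n)$ sheets for which this distance is not small. Conclude by Proposition 1 and the uniform continuity of $D$. □

### 3.2 Braid invariance

The braid group acts on factorizations by the Hurwitz moves $(\tau_j,\tau_{j+1})\mapsto(\tau_j\tau_{j+1}\tau_j,\tau_j)$.

**Corollary 1.** Let $\beta_n$ be a deterministic product of $o(n^{1/4}/\log n)$ permutation braids and their inverses. There are random sets $A_n$ such that, in probability,
$$\frac{|A_n|}{n}\to1\qquad\text{and}\qquad n^{-1/4}\max_{a,b\in A_n}\left|d_\tau(a,b)-d_{\beta_n\tau}(a,b)\right|\to0 .$$

*Proof.* By Lemma 1, the poles of $\beta_n\tau$ are the $p_a(\tau,\mathbf v)$ for a path of length $o(n^{1/4})$. Apply Theorem 2 to $(\tau,\mathbf v)$, and to the uniform factorization $\beta_n\tau$ with the constant path. The poles are the same in both cases. So in any joint subsequential limit the two measures agree, and therefore so do the two metrics. □

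Such a braid may involve more than $n^2$ Hurwitz moves.

### 3.3 Prescribed critical values

**Corollary 2.** For each $n$ fix $2n-2$ complex numbers whose largest and smallest mutual distances have ratio $\exp(o(n^{1/4}))$. Choose a uniform rational function of degree $n$ with these critical values, and send three uniform distinct poles to $0,1,\infty$. Then the empirical measure of its poles converges in law to $\mu$.

*Proof.* Scaling the critical values does not change the poles. Apply Lemma 1 and Theorem 2. □

## 4 The proof that poles are rigid

Fix a configuration $(v_j)$ and a velocity $(w_j)$ with $|w_j-w_l|\le|v_j-v_l|$. Take a uniform covering with labelled poles over $(v_j)$. Let $\lambda(s)$ be the position of $p_4$ when the critical values are $v_j+sw_j$. By symmetry and Minkowski's inequality, Theorem 1 follows from
$$\mathbb E\,|\lambda'(0)|^2\le Cn^{-1/2},\tag{1}$$
where the derivative is spherical. By continuity we may take $(w_j)$ generic.

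No critical values collide for $|s|<1$, so there $\lambda$ is holomorphic and omits $0,1,\infty$. By Montel's theorem it maps a disc of fixed radius around $0$ into a hemisphere. The mean value inequality then bounds $|\lambda'(0)|^2$ by a constant times the spherical area of $\lambda(\{|s|<1\})$, counted with multiplicity.

Now let $s$ range over $\hat{\mathbb C}$. Nothing degenerates at $s=\infty$, as one sees by dividing the critical values by $s$. Each pair $j,l$ collides at one point $s_{jl}$, and these points are distinct. Away from them, the labelled coverings form an unramified cover of degree $h_n$ of the $s$-sphere. By Picard's theorem, $\lambda$ extends meromorphically to its compactification. The mean area above is thus at most $4\pi\deg\lambda/h_n$, and it remains to count the zeros of $\lambda$.

Near $s_{jl}$, fix a small disc $B$ containing only the two colliding values. The surface over the complement of $B$ is uniformly quasiconformal to a fixed surface with marked poles. If three of $p_1,\dots,p_4$ lie in one of its components, compactness of normalized quasiconformal embeddings keeps $\lambda$ away from $0,1,\infty$.

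Otherwise the two local monodromies are equal, and the annulus over $B$ separates the four poles into two pairs. This annulus is a double cover of $B$ branched at two points at distance $\asymp|s-s_{jl}|$. Its modulus is $\pi^{-1}\log(1/|s-s_{jl}|)+O(1)$. So $\lambda$ vanishes exactly when the pairs are $\{1,4\}$ and $\{2,3\}$, and then to order two.

Choose loops for which the two transpositions are adjacent. If the two sides have degrees $a$ and $b$, the other transpositions split into genus zero factorizations of lengths $2a-2$ and $2b-2$. The number of such coverings is
$$\sum_{a+b=n}\binom{n-4}{a-2}\,ab\,\binom{2n-4}{2a-2}h_ah_b\;\le\;(n-4)!\,(2n-4)!\sum_{a+b=n}\frac{a^ab^b}{a!\,b!},$$
where $a,b\ge2$. The last sum is at most $e^n\sum(ab)^{-1/2}\le Ce^n$. By Stirling's formula the count is at most $Cn^{-5/2}h_n$. There are $\binom N2$ collisions, so $\deg\lambda\le Cn^{-1/2}h_n$. This proves (1). □

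## 5 The proof that the limit is the Liouville sphere

The proof of Proposition 1 has four stages.

- We estimate Euclidean sizes in the Brownian sphere (§5.2, §5.3).
- We couple a covering of random degree with that sphere, and map one to the other with bounded energy (§5.4, §5.5).
- We show that limits of these maps are conformal (§5.6).
- We pass to fixed degree (§5.7).

Constants $c,C>0$ may change from line to line.

### 5.1 Mobiles and the Brownian sphere

A *mobile* is a rooted random tree. Each vertex $v$ has a uniform mark $W_v\in(0,1)$, and its children $v'$ are indexed by the points $V_{v'}$ of a rate one Poisson process on $(0,1)$, all independently. It has $n$ vertices with probability $q_n=e^{-n}n^{n-1}/n!\asymp n^{-3/2}$. Put
$$L_{\rm root}=0,\qquad L_{v'}=L_v+V_{v'}-\mathbf 1\{V_{v'}>W_v\}.$$

Give $v$ a white face, a copy of the unit disc, and a black face, a copy of its exterior. The *contour* of $v$ goes once around the white face in unit time, while a label $\Lambda$ increases at unit speed from $L_v$. At time $V_{v'}$ it is interrupted by the contour of $v'$. At time $W_v$ it is interrupted by a tour of the black face, during which $\Lambda$ decreases by one.

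A contour point lies over $e^{2\pi i\Lambda}$. Glue two contour points if they have the same label and $\Lambda$ is no smaller on one of the two arcs between them. Call the resulting surface $S$. The points of $v$ at times $0$ and $W_v$ are its *nodes*.

We use [DPS, Theorem 1] for type $(1^n,1^n)$. There the $2n-1$ edge labels are, up to shift, the cyclic ranks of the critical values and of the image of the marked point. Replacing ranks by independent uniform angles and adding a uniform root gives the following form.

> Given $n$ vertices, $S$ is the covering of Proposition 1, up to a rotation of the target. The point $y_0$ of least label and the starting point $y_1$ are independent uniform points of the galaxy. The other nodes are the critical points. The oriented distance from $y_0$ is $\Lambda-\min\Lambda$, up to an error $1$.

We add a third uniform point $y_2$, and uniformize $S$ by $(y_1,y_2,y_0)=(0,1,\infty)$.

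Let $\mathbb N$ be Itô's measure on Brownian snakes $\omega=(e,Z)$ of duration $\sigma$, with $\mathbb N(\max e\ge1)=1$. Increments of $Z$ have variance one third of the distance in the tree coded by $e$. Let $\eta:[0,\sigma]\to(X,D,\mu)$ be the projection onto the Brownian sphere. Let $x_0,x_1,x_2$ be the images of the time of $\min Z$, of $0$, and of a uniform time. We use these facts [LG1, LG2, LP].

- $D$ is the largest pseudo-metric that vanishes on pairs identified in the tree of $e$ and is at most $Z_s+Z_t-2\min Z$, the minimum being over either arc from $s$ to $t$.
- Two times have the same image exactly when they are identified in the tree of $e$ or in that of $Z$. No time is nontrivially identified in both.
- $D(x_0,\eta(t))=Z_t-\min Z$, and ancestral lines in the tree of $Z$ project to geodesics to $x_0$. The points $x_i$ are independent samples of $\mu$.

By [MS, GM2], $X$ is an LQG sphere with $\gamma=\sqrt{8/3}$. We identify it with $\hat{\mathbb C}$ by $(x_1,x_2,x_0)=(0,1,\infty)$, which is unique up to complex conjugation. Write $B(x,\rho)$ for closed $D$-balls and $B_r(z)$ for Euclidean discs. Diameters and areas $|\cdot|$ are Euclidean unless stated otherwise.

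We write $\mathbf E$ for $\mathbb N$ restricted to a fixed compact range of positive durations. We fix a compact $U\subset\mathbb C\setminus\{0,1\}$ and a small $r_0=r_0(U)$. Constants may depend on these choices.

### 5.2 Removing a subtree

**Lemma 2.** Let $K$ be a continuum with connected complement, avoiding $0,1,\infty$. A univalent map $\psi$ of its complement that fixes these three points moves every point by at most $C\operatorname{diam}K$, in the spherical metric. The set it omits lies within that distance of $K$.

*Proof.* We may assume that $d=\operatorname{diam}K$ is small and, after permuting the three points, that $K$ is far from $\infty$. Write $\psi(z)=az+b+O(1/z)$. Let $\phi$ be the exterior Riemann map of $K$. By the classical bounds for the class $\Sigma$, both $\phi$ and $(\psi\circ\phi-b)/a$ are within $3d$ of their common affine part. So $|\psi(z)-az-b|\le6|a|d$. Taking $z=0,1$ gives $a=1+O(d)$ and $b=O(d)$. □

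Let $\ell$ be the length measure of the tree of $e$. The descendants of a point $\alpha$ occupy a time interval $I_\alpha$ and form a snake $\omega_\alpha$. Put $K_\alpha=\eta(I_\alpha)$.

Deleting $I_\alpha$ leaves a snake $\omega^\circ$ with a marked time $t^\circ$, and a sphere $X^\circ$ with a marked point $x^\circ$. We only consider $\alpha$ for which $K_\alpha$ avoids $0,1,\infty$. By Bismut's decomposition, under $\mathbb N\otimes\ell$,
$$(\omega^\circ,t^\circ,\omega_\alpha)\ \text{ has distribution at most }\ C\,\mathbb N\otimes dt\otimes\mathbb N.\tag{2}$$
Let $g$ be the initial segment, of length $Z_\alpha-\min_{I_\alpha}Z$, of the geodesic from $x^\circ$ to $x_0$ in $X^\circ$.

**Lemma 3.** For almost every $(\omega,\alpha)$, the natural map $\psi:X^\circ\setminus g\to X\setminus K_\alpha$ is conformal, after conjugating $X^\circ$ if necessary.

*Proof.* The metric $D$ is an infimum over chains of pairs of geodesic segments. Deleting $I_\alpha$ affects a link only if the relevant minimum of $Z$ is attained in $I_\alpha$. That link then meets $K_\alpha$ in $X$ and $g$ in $X^\circ$. So $\psi$ is a measure preserving bijection and a local isometry.

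By [GMS, Theorem 1.1], random walk on the Poisson–Voronoi cells of a Brownian sphere converges to Brownian motion in the LQG embedding, modulo time change. By (2), this applies to both spheres. Using corresponding Poisson points, we see that $\psi$ locally maps Brownian paths to Brownian paths. It therefore preserves harmonic functions, so it is conformal or anticonformal. □

### 5.3 Euclidean sizes

Let $r(x,\rho)$ be the smaller of $r_0$ and $\sup_{y\in B(x,\rho)}|y-x|$. On $U$ define
$$\nu_\rho(dx)=\rho^{-4}\,r(x,\rho)^2\,\mu(dx).$$
A *frame* of $x$ is a pair $(z,r)$, where $r$ is the power of $2$ with $4r<r(x,\rho)\le8r$ and $|z-x|<r$.

Let $\mathcal A$ be an event for fields on $B_L(0)$ modulo constants, with $L\ge20$. Let $P(\mathcal A)$ be its probability for the whole-plane Gaussian free field (GFF). It *holds at* $(z,r)$ if it holds for $h(z+r\,\cdot)$, where $h$ is the field of $X$.

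**Lemma 4.** We have $\mathbf E\nu_\rho(U)\le C$. Moreover, let $\mathcal Z$ be any random set. Let $E$ be the set of $x$ such that, for every frame $(z,r)$ of $x$, either $z\in\mathcal Z$, or $\mathcal A$ holds at $(z,r)$, or $Lr>r_0$. Then
$$\mathbf E\nu_\rho(E)\le C\left(\mathbf E|\mathcal Z|+P(\mathcal A)+\rho L^C\right)^c .$$

*Proof.* By [DKRV, AHS] and the Cameron–Martin theorem, near $U$ we have $h=h_0+k$. Here $h_0$ is a GFF normalized on a large circle, the law is weighted by a density with all moments, and the random constant $k$ has exponential tails. Splitting according to $\lfloor k\rfloor$ and using Hölder's inequality, it suffices to work with $h_0$ and to prove the bounds in some $L^p$, $p>1$, for all $\rho$.

Averaging over frames gives
$$\nu_\rho(E)\le C\int dz\sum_r\rho^{-4}\mu(B_r(z))\,\mathbf 1\{D(\partial B_r(z),\partial B_{2r}(z))\le\rho\}\,\mathbf 1_{\rm bad}(z,r),$$
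where "bad" means one of the three alternatives.

Put $R=r^{5/6}e^{\gamma h_0(z,3r)/4}$, where $h_0(z,r)$ is the circle average. The mass and the distance above equal $R^4M$ and $RY$, with $(M,Y)$ independent of $R$ and of fixed law. The variable $M$ has moments of order less than $3/2$, and $1/Y$ has all moments [DFG+]. Each term is at most $G\,w(R/\rho)$, where
$$w(s)=\min(s,1/s),\qquad G=M(1+Y^{-5}).$$

As $r$ halves, $\log R$ is a Gaussian walk with negative drift. So $\Sigma=\sum_rw(R/\rho)$ has all moments, uniformly in $z$ and $\rho$. Also
$$\sum_rGw\,\mathbf 1_{\rm bad}\le\Sigma^{1/5}\Big(\sum_rG^{5/4}w\,\mathbf 1_{\rm bad}\Big)^{4/5}.$$
Without the indicator the last sum has bounded mean. This gives the first bound and, by Hölder's inequality, the contribution of $\mathcal Z$. The terms with $Lr>r_0$ have total mean at most $C\rho L^C$.

For the other terms, write $R=R's$, where $R'$ uses the circle of radius $Lr$. Then $R'$ is independent of $(G,s,\mathbf 1_{\mathcal A})$, whose law does not depend on $r$. Since $\sum_r\mathbb E\,w(R's/\rho)\le C$ for each fixed $s$, the contribution of $\mathcal A$ has mean at most $C\,\mathbb E[G^{5/4}\mathbf 1_{\mathcal A}]\le CP(\mathcal A)^c$. □

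**Lemma 5.** Let $F(\omega^\circ,t^\circ,\omega')\ge0$ vanish unless $\omega'$ has label oscillation at most $\rho$ and duration below a small constant. Then
$$\mathbf E\int\operatorname{diam}(K_\alpha)^2\,F(\omega^\circ,t^\circ,\omega_\alpha)\,\ell(d\alpha)\le C\rho^4\sup_{\omega^\circ,t^\circ}\mathbb NF(\omega^\circ,t^\circ,\cdot),$$
where the integral is over those $\alpha$ for which $K_\alpha$ meets $U$ and has diameter at most $r_0$.

*Proof.* Apply Lemma 2 to $\psi$ and to $\psi^{-1}$. It shows that $x^\circ$ lies in a larger compact subset of $\mathbb C\setminus\{0,1\}$ and that $\operatorname{diam}K_\alpha\le Cr(x^\circ,\rho)$. Now use (2) and Lemma 4 for $X^\circ$. □

Say that $\alpha$ *$(\rho,T)$-encloses* $x$ if
$$\eta^{-1}B(x,\rho)\subset I_\alpha,\qquad|I_\alpha|\le T\rho^4,\qquad K_\alpha\subset B(x,T\rho),\qquad\operatorname{diam}K_\alpha\le r_0 .$$
Say that $x$ is *$(\rho,T)$-screened* if the set of such $\alpha$ has length at least $\rho^2$.

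**Lemma 6.** For $1\le T\le1/\rho$, we have $\mathbf E\nu_\rho(x\text{ is not }(\rho,T)\text{-screened})\le CT^{-c}$.

*Proof. Good annuli.* Divide an annulus into inner, middle and outer parts. Call it *good* if:

- the inner part contains a separating loop shorter than the distance across some ring of that part lying inside the loop;
- the symmetric statement holds in the outer part;
- all geodesics between the two boundary circles of the middle part have a common point.

The first condition prevents a geodesic with both ends outside the annulus from reaching its hole. The first two confine the geodesics of the third to the annulus. So goodness depends only on the field there, modulo constants.

By [GM1, Lemma 3.1], an annular event of fixed positive probability occurs in a positive fraction of $k$ geometrically nested annuli, except with probability $Ce^{-ck}$. The loop conditions have positive probability, as one sees by adding a bump to the field. Hence they have probability close to one for thick parts. So does the third condition, by [GPS, Theorem 1.2]: geodesics from a small enough neighbourhood of $0$ to the outside of a given one share a point. Applying [GM1] again, there are four nested good annuli between radii $10r$ and $Lr/2$, except with probability $CL^{-c}$.

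*Enclosure.* Suppose this happens at a frame $(z,r)$ of $x$ with $Lr\le r_0$. All geodesics from $B(x,\rho)$ to $x_0$ pass through one point $y$ of the first annulus. So the times of $B(x,\rho)$ descend from one point of the tree of $Z$, whose descendants form an interval $J$. Every point of $\eta(J)$ has a geodesic to $x_0$ through $y$. Hence $\eta(J)$ stays within the outer circle of the second annulus.

In the same way, the last two annuli give an interval $J'\supset\eta^{-1}(\eta(J))$ with $\eta(J')\subset B_{Lr/2}(z)$. If $\alpha$ is the lowest point of the tree of $e$ visited during $J$, then $J\subset I_\alpha\subset J'$.

Put $d=D(\partial B_r(z),\partial B_{2r}(z))$, so that $d\le\rho$. By the moment bounds of [DFG+], outside a local event of probability $1/L$, the disc $B_{Lr/2}(z)$ has mass at most $L^Cd^4$ and $D$-diameter at most $L^Cd$. Take for $L$ a small power of $T$. Lemma 4 gives the bound $CT^{-c}$ for points that are not enclosed.

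*Length.* Let $T_1$ be a small power of $T$. Suppose $\alpha_1$ $(\rho,T_1)$-encloses $x$ and $\alpha_2$ $(2T_1\rho,T_1^A)$-encloses it. Since $\nu_\rho\le(2T_1)^4\nu_{2T_1\rho}$, for a large constant $A$ this fails with mean weight at most $CT_1^{-c}$. All points between $\alpha_1$ and $\alpha_2$ then $(\rho,T)$-enclose $x$, and $D(\alpha_1,\alpha_2)\ge T_1\rho$.

If this segment is shorter than $\rho^2$, parametrize it by length. For $p>4$, the Garsia–Rodemich–Rumsey inequality gives
$$1\le C_pT_1^{-p}\rho^{-4}\iint\frac{D(\alpha(s),\alpha(s'))^p}{|s-s'|^{p/2}}\,ds\,ds' .$$
Integrate against $\nu_\rho$ and take the lower of the two points as $\alpha$. By Lemma 5, the mean weight of such $x$ is at most $C_pT_1^{-p}\rho^{-8}(T\rho)^4\,\mathbb NF$, where
$$F=\mathbf 1\{\sigma\le T\rho^4\}\int_0^\sigma dt\int_0^{e_t\wedge\rho^2}(D_y/\sqrt y)^p\,dy .$$
Here $D_y$ is the following bound on the distance from the root to the ancestor of $t$ at height $y$. Let $O$ be the label oscillation along that spine, and $k$ the number of subtrees on its left with oscillation above $\sqrt y$. Skipping those subtrees gives $D_y=2(1+k)(O+2\sqrt y)$.

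In Bismut's decomposition $k$ is Poisson with constant mean, so $D_y/\sqrt y$ has bounded moments. Given $e_t=H$, the event $\sigma\le T\rho^4$ has probability at most $Ce^{-cH^2/T\rho^4}$. By Cauchy–Schwarz, $\mathbb NF\le C_p\sqrt T\rho^4$. The weight is thus at most $C_pT_1^{-p}T^5$, and we take $p$ large. □

### 5.4 A mobile inside the snake

Take $\omega$ with law $\mathbf P=\mathbb N(\,\cdot\,;\max e\ge1)$. Let $t_0$ be the first time $e$ hits $1$. Let $t_{k+1}$ be the first time $e$ is one unit above its minimum since $t_k$. (Such decompositions go back to Neveu and Pitman.)

Each $t_k$ defines a vertex $v$, namely the unit segment of the tree below the point visited at $t_k$. Let $I_v$ be the excursion interval above the base of this segment that contains $t_k$, and let $Z_v$ be the label of the base.

By Itô's theory, children are attached to the segment at the points of a rate one Poisson process, and their snakes are independent with law $\mathbf P$. Writing their heights as $1-V_{v'}$, we obtain the tree of a mobile.

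The *cell* $C_v$ is $I_v$ minus the intervals of the children. Cell durations are i.i.d. with mean one. The duration, its inverse, and the oscillation of $Z$ on a cell have all moments.

It remains to choose the marks $W_v$. Let $s(v)$ count the descendants of $v$, including $v$. The components of the sets $\{2^k\le s<2^{k+1}\}$ are paths, which we call *blocks*. The *head* of a block is its lowest vertex. Given $e$, the increments of $L_v$ along a block should be independent, centred and bounded by $1$, with variances $V(1-V)$. Those of $Z_v$ are independent Gaussians with variances $(1-V)/3$. Both variances have mean $1/6$.

On each block, of length $k$ say, we couple the two walks in two steps.

1. Sakhanenko's theorem [Sa] couples the first walk with a Gaussian walk having the same variances. The maximal error $\Delta$ satisfies $\mathbb Ee^{c\Delta}\le1+\sqrt k$.
2. We build the two Gaussian walks by Lévy's midpoint construction, from the same standard normal variables.

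We then sample the marks given $\omega$, independently over blocks. The result has the law of a mobile.

To bound the error in step 2, suppose that on every subinterval $J$ both total variances are within $K\sqrt{|J|}$ of $|J|/6$, with $K\ge1$. The normal variable attached to $J$ has coefficient $x\sqrt{b/(a(a+b))}$ in a partial sum. Here $a,b$ are the variances of the two halves, and $x\le a$ is that of a subinterval. For the variable giving the endpoint, the coefficient is $x/\sqrt a$, with $a$ the total variance.

If $|J|\ge CK^2$, these expressions have derivatives $O(|J|^{-1/2})$. Otherwise they are $O(K)$. So corresponding coefficients differ by $O(K)$, and the two walks differ by Gaussians of variance $O(K^2\log 2k)$.

Fix a small $\delta>0$. Call $w$ *$T$-regular* if, over its descendants $v$:

- $|C_v|\ge T^{-\delta}$, while the number of children of $v$ and the oscillation of $Z$ on $C_v$ are at most $T^\delta$;
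- $L_v-Z_v$ oscillates by at most $T^\delta$;
- distinct nodes lie over points of the circle at least $\exp(-T^\delta)$ apart.

**Lemma 7.** For each $A$, the following have $\mathbf P$-probability smaller than any power of $1/T$: the root has $s\le T^A$ and is not $T$-regular; the root has $\sigma\le T$ and $s>T^2$.

*Proof.* Use union bounds over at most $T^A$ vertices. Given the abstract tree, the $V_v$ are independent and uniform, and so are the angles of the nodes other than $y_1$. Hoeffding's inequality gives the variance condition with $K=T^{\delta/4}$. An ancestral line meets $O(\log T)$ blocks, and the steps between blocks are bounded by cell oscillations, for which we also use the threshold $T^{\delta/4}$. The last assertion is a large deviation bound for cell durations. □

### 5.5 A map of bounded energy

For a large parameter $m$, apply this construction to a snake under $\mathbb N$, with *mesh units* $m^{-1}$, $m^{-1/2}$, $m^{-1/4}$ for time, height and labels. Parametrize the contour so that $v$ is visited during $C_v$. Place $y_2$ at the same fraction of the white contour as the time of $x_2$ in $[0,\sigma]$. By the law of large numbers, white length and time are asymptotically proportional.

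View $X$ as the round sphere in $\mathbb R^3$. Define $\Psi:S\to\mathbb R^3$ by sending the nodes of $v$ to the image in $X$ of the base of $v$. Extend it affinely along arcs between nodes, and harmonically in faces.

By Douglas' formula, a face with $k$ nodes, smallest gap $\epsilon$ and image of diameter $d$ has energy at most
$$Ckd^2\log(2/\epsilon).\tag{3}$$
Indeed its boundary values have total variation at most $kd$ and Lipschitz constant at most $d/\epsilon$. Share this energy equally among the nodes, and spread the share of $v$ uniformly over $C_v$. Projecting by $\eta$ gives a measure $\mathcal E_m$ on $X$.

**Proposition 2.** Outside an event of vanishing measure, the following holds. The map $\Psi$ sends the faces at the nodes of $v$ to within $o(1)$ of $\eta(C_v)$, uniformly in $v$. For each large $T_1$, on $U$,
$$\mathcal E_m\le C(T_1)\,\nu_{T_1^{3\delta}m^{-1/4}}+\mathcal E_m',\qquad\mathbf E\,\mathcal E_m'(U)\le CT_1^{-c}.$$

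*Proof.* We work in mesh units. Let $t\in C_v$, $x=\eta(t)$ and $\rho_T=T^{3\delta}$. Consider the condition
$$\eta^{-1}B(x,\rho_T)\subset I_w\quad\text{for some $T$-regular }w.\tag{4}$$

*Consequence of (4).* Cells in $I_w$ have $D$-diameter $O(T^{2\delta})$, and $\Lambda-Z$ oscillates by $O(T^\delta)$ on $I_w$. Let $D(x,\eta(s))\le\rho_T/2$, and let $s$ be glued to $s'$ along an arc.

If $w$ is not the root, this arc stays in $I_w$. Otherwise $Z\ge Z_s-O(T^\delta)$ from $s$ to an end of $I_w$, so $\eta(s)$ is within $O(T^\delta)$ of the image of a time outside $I_w$, contrary to (4). In all cases, then, $D(\eta(s),\eta(s'))=O(T^\delta)$.

Every node of a face at a node of $v$ is reached from $t$ by boundedly many such gluings and moves within cells. For large $T$, all these nodes therefore belong to descendants of $w$ and are mapped into $B(x,\rho_T)$. By (3), the density of $\mathcal E_m$ in time at $t$ is at most $CT^{2\delta}r(x,\rho_T)^2$. This is the density of $CT^{14\delta}\nu_{\rho_T}$.

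By Lemma 7, the root is $m^{c_1}$-regular with high probability, for any fixed $c_1>0$. So (4) holds everywhere for $T=m^{c_1}$, which gives the first assertion. For the second, sum over dyadic $T$. With $\rho=\rho_{2T}$, it suffices to show
$$\mathbf E\nu_\rho(\text{(4) fails})\le CT^{-c}\qquad(T\le m^{c_1}),$$
with $c$ independent of $\delta$.

*Failure of (4).* Call $w$ *bad* if $|I_w|\le T$ and $s(w)>T^2$, or if it is a head with $s(w)\le2T^2$ that is not $T$-regular. Given the snake, this has probability at most $b(\omega_w)$, the same probability for the root of the snake $\omega_w$ of $w$. By Lemma 7, $\mathbf Pb$ is smaller than any power of $1/T$.

By Lemma 6, with $A$ large and $c_1$ small, we may assume that $x$ is both $(\rho,\sqrt T)$-screened and $(T^2\rho,T^A)$-screened. Every ancestral segment of length $3$ contains the base of an ancestor vertex. So the first screening gives a vertex $w$ with $|I_w|\le T$ whose interval contains $\eta^{-1}B(x,\rho)$.

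If (4) fails, then either $w$ is bad, or the head of its block is bad and lies at most $2T^2$ generations lower. The second screening then gives a set of $\alpha$, of length at least $1$, such that $\omega_\alpha$ contains $t$ and a bad vertex, and has duration and oscillation at most $T^C$. Apply Lemma 5 with
$$F=\sigma\sum_{I_w\subset I_\alpha}b(\omega_w),$$
restricted to such snakes.

Given $(\omega^\circ,t^\circ)$, the first vertex is detected when $\omega_\alpha$ reaches some height $\varphi\in(0,1]$. This event has $\mathbb N$-measure $1/\varphi$. It is followed by a Poisson$(\varphi)$ number of subtrees of law $\mathbf P$. Hence $\mathbb NF\le T^C\,\mathbf Pb$ uniformly, and this case is negligible. □

Let $u_m:\hat{\mathbb C}\to\mathbb R^3$ be $\Psi$ in the uniformizing coordinate of $S$.

**Lemma 8.** The maps $u_m$ are tight for uniform convergence. Every limit $u$ maps $\hat{\mathbb C}$ onto $X$, fixes $0,1,\infty$, and has connected fibres. On $\Omega=u^{-1}(\mathbb C\setminus\{0,1\})$ it is locally $W^{1,2}$, and preimages of null sets carry no energy.

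*Proof.* We first show that points of $S$ with close images are joined by paths with small image. By compactness, it suffices to treat times $s_m\to s$ and $t_m\to t$ with $\eta(s)=\eta(t)$. If $s,t$ are identified in the tree of $e$, follow the white faces along the mobile. Otherwise follow the running minima of $\Lambda$ from $s_m$ and from $t_m$ until they meet. Both paths have small image. As the image of $\Psi$ becomes dense, every path in $X$ is shadowed by a path in $S$.

Compose $u_m$ with a Lipschitz map that collapses the $\epsilon$-neighbourhoods of the three marked points and moves points by $O(\epsilon)$. By Proposition 2 and Lemma 4, the energy of the composition is tight. By the Courant–Lebesgue lemma, every small enough disc lies in a small disc $B$ such that $u_m(\partial B)$ has diameter $O(\epsilon)$.

Some marked point outside $B$ has its image far from $u_m(\partial B)$. If a point of $B$ did too, we could join the two by a path that avoids $\partial B$, which is impossible. This gives equicontinuity. The first paragraph gives connected fibres.

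Finally, realize the convergence almost surely, and cover a null set by an open set $\mathcal Z$ of area less than $\epsilon$. By lower semicontinuity, Proposition 2 and Lemma 4, the mean energy over $\mathcal Z\cap\operatorname{int}U$ is at most $C(T_1)\epsilon^c+CT_1^{-c}$. Let $\epsilon\to0$, then $T_1\to\infty$. □

### 5.6 The limit map is conformal

**Proposition 3.** Every limit $u$ is the identity or complex conjugation.

*Proof.* Let $\mathbf M$ be the limit measure of $(\omega,u_m)$ along a subsequence, chosen for all ranges of durations at once. Since its fibres are connected, $u$ satisfies the maximum principle on $\Omega$. Being $W^{1,2}$, it is differentiable almost everywhere there [R, Chapter VI].

A point with nonzero Jacobian is isolated in its fibre, so it is the whole fibre. The sign of its Jacobian is then the degree of $u$. The differentials at these points map circles to a field of ellipses on $X$. Let $\kappa$ be its Beltrami coefficient, extended by zero.

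Points with zero Jacobian have null image, so they carry no energy. Thus if $\kappa=0$ almost everywhere, $u$ is holomorphic or antiholomorphic on $\Omega$, and on $\hat{\mathbb C}$ by Radó's theorem. The proposition then follows. We show that $\kappa=0$ in three steps.

*Step 1: removal preserves the ellipses.* Sum over non-root vertices and remove the subtree. By Mecke's formula, this gives a mobile, an attachment point with length measure on its white contour, and an independent mobile. Couple the pruned mobile with its own snake, and form its map $u_m^\circ$. That snake is asymptotically $\omega^\circ$, since both are approximated by the heights and labels of the pruned mobile.

Vertices have asymptotic density $2\sqrt m$ along branches. So we obtain in the limit a measure under which $(\omega,u,\alpha)$ has distribution $\mathbf M\otimes\ell$, and
$$(\omega^\circ,u^\circ,t^\circ,\omega_\alpha)\ \text{ has distribution at most }\ C\,\mathbf M\otimes dt\otimes\mathbb N.\tag{5}$$

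Inserting the subtree changes a gluing of the pruned surface only if its arc contains the attachment point and its level exceeds the least inserted label. In the limit such points lie on $g$. So on compact subsets of the domain $(u^\circ)^{-1}(X^\circ\setminus g)$, the pruned surface eventually embeds conformally in $S$, fixing $0,1,\infty$.

By Montel's theorem these embeddings have a holomorphic limit $\chi$ with $u\circ\chi=\psi\circ u^\circ$. It is not constant, hence univalent. Therefore
$$\kappa^\circ=(\kappa\circ\psi)\,\overline{\psi'}/\psi'\quad\text{almost everywhere off }g.\tag{6}$$

*Step 2: a lower bound.* Suppose that, for some $U$, range of durations and $\epsilon>0$, the set $\{z\in U:|\kappa(z)|>\epsilon\}$ has mean area $4\vartheta>0$.

For fixed $z$, the ratio $\rho^4/\mu(B(z,\rho))$ is tight as $\rho\to0$. To see this, stop the walk $R$ of Lemma 4 when it falls below a small multiple of $\rho$; the recentred field inside is independent, with fixed law.

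Also, for small $\rho$, if $z$ is not $(\rho,T)$-screened then no point of $B(z,\rho)$ is $(2\rho,T/16)$-screened. By Fubini's theorem, the unscreened $z$ with $\mu(B(z,\rho))\ge\epsilon'\rho^4$ have area at most $C/\epsilon'$ times the $\nu_{2\rho}$-weight of those points. So by Lemma 6 we can fix $T$ such that unscreened points of $U$ have mean area at most $\vartheta$, for all small $\rho$.

Call $z$ *flat* if the average of $|\kappa-\kappa(z)|$ over $B_r(z)$ is at most $\zeta$ for all $r\le r_1$. For each $\zeta$, the mean area of non-flat points in a compact set tends to zero with $r_1$.

Let $\mathcal T$ be the set of $\alpha$ such that:

- $K_\alpha$ has diameter at most $r_0$ and contains a flat point $z\in U$ with $|\kappa(z)|>\epsilon$;
- $\omega_\alpha$ has duration at most $T\rho^4$ and oscillation in $[\rho,2T\rho]$.

For small $r_1$ and $\rho$, the definition of screening gives
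$$\mathbf M\int_{\mathcal T}|K_\alpha|\,\ell(d\alpha)\ge2\vartheta\rho^2 .\tag{7}$$

*Step 3: an upper bound.* Fix $\theta>0$. Let $\mathcal A$ be the event that some geodesic of the internal metric of $B_{10}(0)$, contained in $B_9(0)$, has the following property. Its complement carries a univalent map $w+O(1/w)$ that is within $\zeta'$ of the identity on $|w|=25$ and omits an area greater than $\theta$.

Then $P(\mathcal A)\to0$ as $\zeta'\to0$. Otherwise, with positive probability, such geodesics would converge to a geodesic or a point, and the maps would converge to the identity on its connected complement. That limit would have area at least $\theta$. But geodesics have zero area, because almost every point is surrounded by arbitrarily small good annuli.

Now let $\alpha\in\mathcal T$. Suppose $x^\circ$ has a frame $(z',r)$, for the radius $2T\rho$, such that $z'$ is flat for $\kappa^\circ$, the event $\mathcal A$ fails, and $Cr\le r_1$. Then $g\subset B_{9r}(z')$.

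On the annulus $20r<|w-z'|<30r$ we have $|\psi'|\asymp1$, and by Lemma 2 its image lies in $B_{Cr}(z)$. By (6) and flatness at $z$ and $z'$, the function $\overline{\psi'}/\psi'$ is within $C\zeta/\epsilon$ of a constant there, in mean.

A holomorphic function of constant argument is constant. So, by normality, if $\zeta$ is small, then $\psi$ is within $\zeta'$ of the identity after rescaling and affine normalization. Since $\mathcal A$ fails, $|K_\alpha|\le C\theta\,r(x^\circ,2T\rho)^2$.

Let $E$ be the set of $x^\circ$ with no such frame. On $E$ we still have $|K_\alpha|\le Cr(x^\circ,2T\rho)^2$. Snakes with oscillation at least $\rho$ have $\mathbb N$-measure $C\rho^{-2}$. So by (5), the left side of (7) is at most
$$CT^4\rho^2\left(\theta+\mathbf M\nu_{2T\rho}(E)\right).$$
Choose $\theta,\zeta',\zeta,r_1,\rho$ small, in this order. By Lemma 4, with $L=Cr_0/r_1$, the bracket is arbitrarily small. This contradicts (7). □

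### 5.7 Fixed degree

*Proof of Proposition 1.* In a mobile with $n$ vertices, let $Y$ count the vertices with $s(v)\in[\epsilon n,2\epsilon n]$. By Mecke's formula,
$$\mathbb EY=\sum_{\epsilon n\le k\le2\epsilon n}\frac{q_k(n-k)q_{n-k}}{q_n}\asymp\sqrt{n/\epsilon}.$$
By the same formula, pairs with disjoint subtrees contribute $(1+O(\epsilon))(\mathbb EY)^2$ to $\mathbb EY^2$. Nested pairs contribute $O(\sqrt{\epsilon n}\,\mathbb EY)=O(\epsilon)(\mathbb EY)^2$.

So, up to $O(\sqrt\epsilon)$ in total variation, the mobile is built as follows. Choose $k$ with the weights above. Then graft a mobile with $k$ vertices at a uniform point of an independent mobile with $n-k$ vertices.

The law of $n-k$ has bounded density with respect to the weights $q$, restricted to its range and normalized. So Proposition 3 applies to the large mobile with $m=n$. Up to conjugation, its faces visited at time $t$ are uniformly close to $\eta(t)$.

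The grafted labels have range $O((\epsilon n)^{1/4})$ in probability. The graft therefore changes the surface only within a disc around a $\mu$-typical point, whose radius tends to zero with $\epsilon$. With high probability it leaves the three marked points in place. By Lemma 2 it barely moves the other points, and the grafted faces lie near that disc.

Let $n\to\infty$, then $\epsilon\to0$. We find that all faces become small, that the normalized length measure of the galaxy converges to $\mu$, and that the oriented distance from $y_0$, times $n^{-1/4}$, converges uniformly to $D(\infty,\cdot)$. The ambiguity by conjugation disappears, because $f\mapsto1/\overline{f(\bar z)}$ preserves the law of the covering and the law of $(\mu,D)$ is also symmetric.

Any further uniform point can play the role of $y_0$. Replacing $f$ by $1/f$ reverses the orientation, so distances *to* such a point converge too. Since $\mu$ determines $D$, these convergences hold jointly for finitely many uniform points, with one metric $D$. Such points become dense, and the triangle inequality gives uniform convergence over all pairs.

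Finally, the black faces of $y_0,y_1,y_2$ are independent and uniform, and their poles tend to $\infty,0,1$. Normalizing at these poles changes the coordinate by $o(1)$. Each black face carries mass $1/n$. Skorokhod's representation gives the coupling. □

## 6 Concluding remarks

1) Corollary 1 needs some restriction on the braid. By the theorem of Clebsch and Hurwitz, the braid group acts transitively on factorizations. A uniform element of its finite image therefore makes $\beta\tau$ independent of $\tau$, and so some deterministic braids change distances by order $n^{1/4}$. We do not know whether the exponent $1/4$ in the allowed length is optimal, or whether the exceptional sheets can be dispensed with.

2) Proposition 1 shows that oriented distances are asymptotically symmetric, as conjectured in [DPS]. The comparison with non-oriented graph distances, also conjectured there, is not treated here.

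3) The only enumerative input in Theorem 1 is that a given collision separates four poles into two pairs with probability $O(n^{-5/2})$. It would be interesting to carry out this count for double Hurwitz numbers and in higher genus.
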